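\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,esint,cite}
\usepackage[paper=a4paper,margin=2.2cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\renewcommand{\div}{\operatorname{div}}
\newcommand{\na}{\nabla}
\newcommand{\nt}{\nabla^{\rm tr}}
\newcommand{\ve}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\ga}{\gamma}
\newcommand{\cD}{\mathcal D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\pf}{\noindent{\it Proof.} }
\newcommand{\epf}{\hfill$\Box$\medskip}

\title{Partial regularity and vacuum formation for the compressible
quantum Navier-Stokes equations with degenerate viscosity}
\author{Claude}
\date{Autonomous unpublished manuscript}

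\begin{document}
\maketitle

\begin{abstract}
We consider the compressible quantum Navier-Stokes equations on the three dimensional torus, with or without damping. For all positive viscosity and dispersive coefficients, all adiabatic exponents $\ga\ge1$, and all data of finite energy and entropy, we construct a global weak solution which is smooth on an open set carrying all the mass. At almost every time it is smooth wherever the density is positive, and after a finite time it is smooth and free of vacuum. With cubic damping, the singular points outside the vacuum form a set of parabolic dimension at most one. We also prove that global regularity fails in general: if dispersion is strong enough compared with viscosity, there are smooth positive data whose solution develops vacuum in finite time.
\end{abstract}

Keywords: compressible quantum Navier-Stokes equations; global weak solutions; partial regularity; vacuum; self-similar singularity.

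Math Subject Classification: 35Q35; 76N10; 35B65; 35B44

\section{Introduction}

This paper concerns the quantum Navier-Stokes (QNS) equations with damping,
\begin{equation}\label{qns}
\begin{cases}
\rho_t+\div(\rho u)=0,\\
(\rho u)_t+\div(\rho u\otimes u)-2\nu\div(\rho\cD u)+\na P
-2\ka^2\rho\na\Big(\dfrac{\Delta\sqrt\rho}{\sqrt\rho}\Big)+r_0u+r_1\rho|u|^2u=0,
\end{cases}
\end{equation}
posed for $t>0$ on $\Omega=\mathbb R^3/\mathbb Z^3$, with the initial conditions
\begin{equation}\label{ic}
\rho|_{t=0}=\rho_0,\qquad \rho u|_{t=0}=m_0 .
\end{equation}
The unknowns are the density $\rho$ and the velocity $u$. We write $\cD u$ and $\cA u$ for the symmetric and antisymmetric parts of $\na u$. The pressure is $P=\rho^\ga$ with $\ga\ge1$, the viscosity coefficient is $\nu>0$, and the dispersive coefficient is $\ka>0$. The damping constants $r_0,r_1\ge0$ may vanish. For smooth positive $\rho$,
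\begin{equation}\label{K}
2\rho\na\Big(\frac{\Delta\sqrt\rho}{\sqrt\rho}\Big)=\div\mathbb K,\qquad
\mathbb K\triangleq2\sqrt\rho\,\na^2\sqrt\rho-2\na\sqrt\rho\otimes\na\sqrt\rho=\rho\na^2\log\rho ,
\end{equation}
so the undamped system belongs to the Navier-Stokes-Korteweg family.

The theory of weak solutions rests on the energy and on the entropy of Bresch-Desjardins (BD) \cite{BD}. In three dimensions, J\"ungel \cite{J} treated $\ka>\nu$, $\ga>3$, with test functions of the form $\rho\phi$. Antonelli-Spirito \cite{AS} obtained finite energy weak solutions for $1<\ga<3$ and $\ka<\nu<\frac{3\sqrt2}4\ka$. The damped system was solved by Vasseur-Yu \cite{VY}. Lacroix-Violet and Vasseur \cite{LV} used renormalization in the velocity to cover all $\nu,\ka>0$ and $\ga>1$; see \cite{AHS,CCH} for the whole space and the isothermal case. L\"u-Zhang-Zhong \cite{LZZ} stressed that these constructions do not define $\na u$ as a function. For
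\begin{equation}\label{lzz}
1<\ga<3,\qquad 11\ka\le\nu,\qquad r_0,r_1>0,
\end{equation}
they built weak solutions with $\sqrt\rho u\in L^2(0,T;H^1)$. None of these results provides a single point near which the solution is smooth.

For regular data with everywhere positive density, and without damping, much more is known when $\ka=\nu$. Huang-Meng-Zhang \cite{HMZ} proved the global existence of large strong solutions in that case for $1\le\ga<7/3$. Larger exponents and other domains are treated in \cite{HGL,HM,GHL,LLZ}, and Huang-Zhou \cite{HZ} reach $\ga\le3$ for the system with Poisson coupling. In one dimension, Chen-Zhao \cite{CZ} allow $\ka\le\nu$. For Korteweg systems with viscosity $\rho^\alpha$, strong solutions are global for certain $\alpha<1$ close to one \cite{GHMZ} and may implode for certain $\alpha<1/2$ \cite{GH}.

This leaves two questions about \eqref{qns}. How regular are weak solutions for general coefficients and data? Do smooth positive data always give global smooth solutions, as they do for $\ka=\nu$ and moderate $\ga$? We prove a partial regularity theorem in the spirit of Caffarelli-Kohn-Nirenberg \cite{CKN} for the whole range of parameters, and we answer the second question in the negative.

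We use the following notation. We write $\int\cdot\,dx=\int_\Omega\cdot\,dx$, $L^q=L^q(\Omega)$, $H^k=H^k(\Omega)$, and $\fint$ for a mean value. Our conventions are $(\na u)_{ij}=\partial_ju_i$, $(\nt u)_{ij}=\partial_iu_j$ and $(\div A)_i=\partial_jA_{ij}$. For $X=(x,t)$ put $\|X\|=\max\{|x|,|t|^{1/2}\}$ and
\[
Q_r(X)=B_r(x)\times(t-r^2,t+r^2),\qquad Q_r^-(X)=B_r(x)\times(t-r^2,t].
\]
The H\"older space $C^{1/2}$ and the Hausdorff measures $\mathcal P^k$ refer to this parabolic metric, in which space-time has dimension five.

The initial data are assumed to satisfy
\begin{equation}\label{data}
\begin{cases}
0\le\rho_0\in L^\ga,\quad\rho_0\not\equiv0,\quad\sqrt{\rho_0}\in H^1,\\
m_0=0\text{ a.e. on }\{\rho_0=0\},\quad|m_0|^2/\rho_0\in L^1,\\
\log\rho_0\in L^1\quad\text{if }r_0>0 .
\end{cases}
\end{equation}
Let $\Pi(\rho)=\int_1^\rho(\rho-s)s^{-1}P'(s)ds$ and $h(\rho)=r_0(\rho-1-\log\rho)$, with $h\equiv0$ if $r_0=0$. Set
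\[
E_0=\int\Big(\frac{|m_0|^2}{2\rho_0}+2\ka^2|\na\sqrt{\rho_0}|^2+\Pi(\rho_0)\Big)dx,\qquad
B_0=(1+r_1)E_0+\int\big(|\na\sqrt{\rho_0}|^2+h(\rho_0)\big)dx .
\]

\begin{definition}\label{def}
A pair $(\rho,u)$ is a global weak solution to \eqref{qns}--\eqref{ic} if the following holds for every $T>0$. First,
\[
\begin{cases}
0\le\rho\in C([0,T];L^1)\cap L^\infty(0,T;L^\ga),\quad
\sqrt\rho\in L^\infty(0,T;H^1)\cap L^2(0,T;H^2),\\
\sqrt\rho u\in L^\infty(0,T;L^2),\quad r_0u\in L^2(0,T;L^2),\quad r_1\rho^{1/4}u\in L^4(0,T;L^4).
\end{cases}
\]
Next, $\rho(0)=\rho_0$, and there is $\mathbb G\in L^2(0,T;L^2)$ such that, as distributions,
\begin{equation}\label{G}
\rho_t+\div(\rho u)=0,\qquad\na(\rho u)=\sqrt\rho\,\mathbb G+2\sqrt\rho u\otimes\na\sqrt\rho .
\end{equation}
Finally, for all $\phi\in C_c^\infty(\Omega\times[0,T);\mathbb R^3)$,
\begin{equation}\label{mom}
\begin{aligned}
&\int m_0\cdot\phi(x,0)dx+\int_0^T\!\!\int\Big(\rho u\cdot\phi_t
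+\big(\rho u\otimes u-\nu\sqrt\rho(\mathbb G+\mathbb G^{\rm tr})-\ka^2\mathbb K\big):\na\phi+P\div\phi\Big)dxdt\\
&\qquad=\int_0^T\!\!\int(r_0u+r_1\rho|u|^2u)\cdot\phi\,dxdt .
\end{aligned}
\end{equation}
\end{definition}

The main result is the following.

\begin{theorem}\label{th1}
Let $\nu,\ka>0$, $\ga\ge1$, $r_0,r_1\ge0$, and assume \eqref{data}. Then there are a global weak solution $(\rho,u)$ to \eqref{qns}--\eqref{ic} and an open set $\cR\subset\Omega\times(0,\infty)$ such that
\[
\rho>0\quad\text{in }\cR,\qquad(\rho,u)\in C^\infty(\cR),
\]
and the following properties hold.
\begin{itemize}
\item[\rm(i)] For almost every $t>0$, $\rho(\cdot,t)$ is continuous and $\{x:(x,t)\in\cR\}=\{x:\rho(x,t)>0\}$. If $r_0>0$, then $\cR$ has full measure.
\item[\rm(ii)] There is $T_*<\infty$ such that $\Omega\times(T_*,\infty)\subset\cR$.
\item[\rm(iii)] The set of singular points outside the vacuum,
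\[
\mathcal S\triangleq\Big\{X\in(\Omega\times(0,\infty))\setminus\cR:\ \limsup_{r\to0}\fint_{Q_r(X)}\rho>0\Big\},
\]
has $\sigma$-finite $\mathcal P^1$ measure if $r_1>0$, and $\sigma$-finite $\mathcal P^3$ measure if $r_1=0$.
\item[\rm(iv)] Let $\na u$ be the classical gradient in $\cR$, and set $u=0$, $\na u=0$ elsewhere. Then one can take $\mathbb G=\sqrt\rho\na u$. If $r_1>0$, then $\na(\sqrt\rho u)=\sqrt\rho\na u+u\otimes\na\sqrt\rho$ as distributions on $\Omega\times(0,\infty)$. For almost every $t>0$,
\begin{equation}\label{en}
\int\Big(\frac12\rho|u|^2+2\ka^2|\na\sqrt\rho|^2+\Pi(\rho)\Big)dx
+\int_0^t\!\!\int\big(2\nu\rho|\cD u|^2+r_0|u|^2+r_1\rho|u|^4\big)dxds\le E_0,
\end{equation}
\begin{equation}\label{bd}
\begin{aligned}
&\int\big(|\na\sqrt\rho|^2+h(\rho)\big)dx+\int_0^t\!\!\int\big(\rho|\na u|^2+|\na\rho^{\ga/2}|^2\big)dxds\\
&\quad+\int_0^t\!\!\int\big(\ka^2|\na^2\sqrt\rho|^2+\ka^2|\na\rho^{1/4}|^4+\ka\sqrt{r_1}\,|u\otimes\na\sqrt\rho|^2\big)dxds\le C(\nu,\ga)B_0 .
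\end{aligned}
\end{equation}
\end{itemize}
If $\rho_0>0$ and $m_0$ are smooth, the solution agrees with the classical one as long as the latter exists.
\end{theorem}

\begin{remark}
Part {\rm(iv)} extends the regularity obtained in \cite[Theorem 1.1]{LZZ}, including $\sqrt\rho u\in L^2(0,T;H^1)$, from the range \eqref{lzz} to all $\nu,\ka>0$, $\ga\ge1$, $r_0\ge0$, $r_1>0$. Existence alone is known for $\ga>1$ from \cite{VY,LV}. The main new content is {\rm(i)--(iii)}. In particular, in the setting of \cite{LZZ} the velocity is $C^\infty$ outside a closed null set, so $\na u$ is a function in the classical sense.
\end{remark}

\begin{remark}
By {\rm(ii)}, any vacuum disappears in finite time. For one dimensional flows without capillarity this phenomenon was found by Li-Li-Xin \cite{LLX}.
\end{remark}

The second result shows that one cannot take $T_*=0$ in Theorem \ref{th1}, even for smooth positive data.

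\begin{theorem}\label{th2}
There is an absolute constant $\delta_0>0$ with the following property. Let $\ga\ge1$, $r_0=0$, $0<\nu\le\delta_0\ka$ and $0\le\ka r_1\le\delta_0$. Then there are $T>0$, $\alpha\in(1,3)$, $C>0$ and a solution $(\rho,u)\in C^\infty(\Omega\times[0,T))$ of \eqref{qns} such that
\begin{equation}\label{cav}
C^{-1}(x_1^2+T-t)^\alpha\le\rho(x,t)\le C(x_1^2+T-t)^\alpha\qquad\text{for }|x_1|\le\tfrac12,\ 0\le t<T .
\end{equation}
\end{theorem}

\begin{remark}
Thus the global regularity theorem of \cite{HMZ} does not extend to all ratios $\ka/\nu$. We do not decide whether smooth positive data can become singular when $\ka<\nu$ or $\nu<\ka<\nu/\delta_0$. Nor do we know whether the vacuum has measure zero when $r_0=0$, or whether $\mathcal P^3$ can be replaced by $\mathcal P^1$ in {\rm(iii)} when $r_1=0$.
\end{remark}

Let us describe the proofs. Following the augmented formulation of \cite{BDZ,BGL}, we regard $v=\na\log\rho$ as a second velocity. Truncating only the drift and the lower order forces then gives a semilinear parabolic system with global smooth solutions.

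The main step is an $\ve$-regularity criterion for these solutions. The usual proof needs a local energy inequality. This is not available here when $r_1=0$, because the flux $\rho|u|^3$ is not controlled near vacuum. Instead we measure the distance to a constant state by a bounded excess. At scale $s$ this excess decays up to an error which essentially involves only the dissipation at velocities of size $1/s$. These errors are summable in $s$, uniformly on the boundary of a suitably chosen cylinder. A first-time argument then carries regularity from that boundary to the interior. A good boundary is also selected, for incompressible flows and with a different continuation, by Albritton-Barker-Prange \cite{ABP}. The criterion gives pointwise convergence of the velocities almost everywhere outside the vacuum, and we pass to the limit with the renormalization of \cite{LV}.

For Theorem \ref{th2}, planar flows with $\nu\ll\ka$ solve a perturbed complex Burgers equation. Zeros of the Cole-Hopf transform produce singularities of such equations, as in Pol\'a\v cik-\v Sver\'ak \cite{PS}. We perturb the self-similar solution given by a quadratic heat polynomial, and transfer it to the torus by the Lyapunov-Perron method.

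Section 2 contains the approximate system and its global and local estimates. Section 3 studies the limit and the set $\cR$. Theorems \ref{th1} and \ref{th2} are proved in Sections 4 and 5.

\section{A priori estimates}

Fix a smooth, nondecreasing, concave function $\lambda$ on $[0,\infty)$ which equals $s$ on $[0,1]$ and is constant on $[2,\infty)$. For $n,K>0$ put
\[
\lambda_n(s)=n\lambda(s/n),\quad p_n(\rho)=\lambda_n(P'(\rho)),\quad a_n(\rho)=\lambda_n(r_0/\rho),\quad
\Theta_K(z)=\lambda_K(|z|)\frac z{|z|}.
\]
Then $0\le s\lambda_n'(s)\le\lambda_n(s)\le\min\{s,2n\}$, and $\lambda_n(s)$ increases to $s$ with $n$. The map $\Theta_K$ is smooth and $1$-Lipschitz, and it is the identity for $|z|\le K$.

The unknowns of the approximate system are $\rho>0$ and $V=(u,v)\in\mathbb R^6$. We write
\[
g=\na\log\rho,\quad Y=(u,v,g),\quad z=u+\nu v,\quad w=u+2\nu v,\quad b=\Theta_K(z)-\nu g,
\]
and a dot stands for $\partial_t+b\cdot\na$. The system is
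\begin{equation}\label{app}
\begin{cases}
\rho_t+\div(\rho b)=0,\\
\rho\dot u=\div\big(\rho(2\nu\cD u+\ka^2\nt v)\big)-\rho F,\\
\rho\dot v=\div\big(\rho(2\nu\cA v-\nt u)\big),
\end{cases}
\qquad F\triangleq p_n(\rho)v+\big(a_n(\rho)+r_1\lambda_n(|u|^2)\big)u .
\end{equation}
At $t=0$ we prescribe
\begin{equation}\label{appdata}
\rho=e^{\Delta/n}\rho_0>0,\qquad\rho u=e^{\Delta/n}m_0,\qquad v=\na\log\rho .
\end{equation}
By Jensen's inequality, this smoothing increases neither $E_0$ nor $B_0$. If $\rho_0>0$ and $m_0$ are already smooth, we omit it.

Differentiating $(\log\rho)_t+b\cdot g+\div b=0$ gives $\rho\dot g=-\div(\rho\nt b)$. Together with \eqref{app}, this yields
\begin{equation}\label{alt}
\begin{aligned}
\rho\dot w&=\div\big(\rho(2\nu\cA w+\ka^2\nt v)\big)-\rho F,\\
\rho\dot v&=\div\big(\rho(2\nu\cD v-\nt w)\big)=\div\big(\rho(\nu\na v-\nt z)\big),\\
\rho\dot g&=\div\big(\rho(\nu\na g-\nt\Theta_K(z))\big).
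\end{aligned}
\end{equation}
We abbreviate the equations for $V$ and $Y$ as
\begin{equation}\label{short}
\rho\dot V=\div(\rho\mathbb A\na V)-\rho(F,0),\qquad
\rho\dot Y=\div(\rho J)-\rho(F,0,0),\qquad|J|\le C|\na Y|,
\end{equation}
where $\mathbb A$ is a constant tensor. In the scalar product associated with $|u|^2+|w|^2+2\ka^2|v|^2$, the cross terms cancel and
\begin{equation}\label{coer}
\langle\mathbb A\na V,\na V\rangle=2\nu\big(|\cD u|^2+|\cA w|^2+\ka^2|\na v|^2\big)\ge C^{-1}|\na V|^2 .
\end{equation}
Hence $\partial_t-\cL$, with $\cL\triangleq\div\mathbb A\na$, is strongly parabolic for all $\nu,\ka>0$. We use freely the classical kernel bounds and the $L^q$ and Schauder estimates for parabolic systems with constant coefficients \cite{E,LSU}. In this section $C$ depends only on $\nu,\ka,r_1$.

We first show that \eqref{app} is globally solvable and that it is consistent with \eqref{qns}.

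\begin{lemma}\label{l1}
The problem \eqref{app}--\eqref{appdata} has a unique global smooth solution with $\rho>0$. For each integer $n\ge1$ one can choose $K=K_n\ge n$ so that $e\triangleq v-g$ and $f\triangleq z-\Theta_K(z)$ satisfy
\begin{equation}\label{defect}
\sup_{0\le t\le n}\int\rho|e|^2dx+\int_0^n\!\!\int\rho\big(|\na e|^2+|Y||e|+|Y||f|\big)dxdt\le n^{-3}.
\end{equation}
\end{lemma}
\pf The first equation reads $\rho_t-\nu\Delta\rho=-\div(\rho\Theta_K(z))$. So \eqref{app} is a semilinear parabolic system for $(\rho,V)$ with first order nonlinearity, and it has a unique maximal smooth solution with $\rho>0$.

Let $|Y|_*^2=|u|^2+|w|^2+2\ka^2|v|^2+\eta|g|^2$. For small $\eta=\eta(\nu,\ka)>0$, \eqref{coer} and \eqref{alt}$_3$ give $\langle J,\na Y\rangle_*\ge C^{-1}|\na Y|^2$. With $N=1+|Y|_*^2$ and $p>2$, \eqref{short} implies
\[
\frac1p\frac d{dt}\int\rho N^{\frac p2}dx+\big(C^{-1}-C(p-2)\big)\int\rho N^{\frac p2-1}|\na Y|^2dx\le Cn\int\rho N^{\frac p2}dx .
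\]
Fix $p>2$ so that the bracket is positive. By Gronwall's inequality, for $t\le T$ in the interval of existence,
\begin{equation}\label{Lp}
\int\rho N^{\frac p2}dx+\int_0^t\!\!\int\rho N^{\frac p2-1}|\na Y|^2dxds\le C_{n,T},
\end{equation}
where $C_{n,T}$ depends on the data but not on $K$.

Next, $|\Theta_K|\le2K$, and $\varrho=1/\rho$ satisfies
\[
\varrho_t-\nu\Delta\varrho=\div(\varrho\Theta_K)+2\varrho\,\Theta_K\cdot g-2\nu\varrho|g|^2\le\div(\varrho\Theta_K)+2\nu^{-1}K^2\varrho .
\]
Duhamel's formula and the singular Gronwall inequality bound $\rho$ and $\varrho$ on finite time intervals. The $L^q$ theory then bounds $g$ in $L^q_{x,t}$ for every $q<\infty$. We have
\[
|V_t-\cL V|\le C_{n,K}\big((1+|g|)|\na V|+|V|\big),
\]
and $\|V\|_{L^\infty}+\|\na V\|_{L^\infty}\le\ve\|V\|_{W^{2,1}_q}+C_\ve\|V\|_{L^2}$ in space-time for $q>5$. With \eqref{Lp}, this bounds $V$, and then $\rho$, in $W^{2,1}_q$. Hence the solution is global.

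Finally, $|f|\le|z|1_{\{|z|>K\}}$ and $|\na f|\le|\na z|1_{\{|z|>K\}}$. Thus \eqref{Lp} gives
\[
\int_0^n\!\!\int\rho(|f|^2+|\na f|^2)dxdt\le C_nK^{2-p}.
\]
By \eqref{alt}, $\rho\dot e=\div(\rho(\nu\na e-\nt f))$ and $e|_{t=0}=0$. Testing with $e$ bounds $\sup_{t\le n}\int\rho|e|^2+\int_0^n\!\int\rho|\na e|^2$ by $C_nK^{2-p}$. The Cauchy-Schwarz inequality and \eqref{Lp} now give \eqref{defect} for large $K$.\epf

From now on $K=K_n$. Define $\Pi_n$ and $h_n$ by $\Pi_n''=p_n/\rho$ and $h_n''=a_n/\rho$, with value and slope zero at $\rho=1$. They are nonnegative and increase to $\Pi$ and $h$. The next lemma contains the energy and BD entropy estimates.

\begin{lemma}\label{l2}
As $n\to\infty$, uniformly for $0\le t\le n$,
\begin{equation}\label{enn}
\int\Big(\frac\rho2\big(|u|^2+\ka^2|v|^2\big)+\Pi_n\Big)dx
+\int_0^t\!\!\int\rho\Big(2\nu|\cD u|^2+\big(a_n+r_1\lambda_n(|u|^2)\big)|u|^2\Big)dxds\le E_0+o(1),
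\end{equation}
\begin{equation}\label{bdn}
\begin{aligned}
&\int\big(\rho|Y|^2+h_n\big)dx+\int_0^t\!\!\int\rho\big(|\na u|^2+p_n|v|^2+p_n|g|^2\big)dxds\\
&\qquad+\ka^2\int_0^t\!\!\int\rho\big(|\na v|^2+|\na g|^2+|g|^4\big)dxds\le C(\nu)B_0+o(1).
\end{aligned}
\end{equation}
\end{lemma}
\pf The continuity equation gives
\[
\frac d{dt}\int\Pi_ndx=\int\rho p_n\,g\cdot b\,dx,\qquad\frac d{dt}\int h_ndx=\int\rho a_n\,g\cdot b\,dx .
\]
Since $b=u+\nu e-f$, we have $|g\cdot b-v\cdot u|\le C|Y|(|e|+|f|)$. Let $R_n$ denote any term bounded by $Cn\int\rho|Y|(|e|+|f|)dx$. By \eqref{defect}, $\int_0^n|R_n|dt\to0$. Write $d_n=a_n+r_1\lambda_n(|u|^2)$.

Testing \eqref{app}$_{2,3}$ with $u$ and $\ka^2v$, we obtain
\[
\frac d{dt}\int\Big(\frac\rho2(|u|^2+\ka^2|v|^2)+\Pi_n\Big)dx+\int\rho\big(2\nu|\cD u|^2+2\nu\ka^2|\cA v|^2+d_n|u|^2\big)dx=R_n,
\]
which proves \eqref{enn}. Testing \eqref{alt}$_{1,2}$ with $w$ and $\ka^2v$, we obtain
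\[
\begin{aligned}
&\frac d{dt}\int\Big(\frac\rho2(|w|^2+\ka^2|v|^2)+\Pi_n+2\nu h_n\Big)dx
+\int\rho\big(2\nu|\cA w|^2+2\nu\ka^2|\cD v|^2+2\nu p_n|v|^2+d_n|u|^2\big)dx\\
&\qquad=-2\nu r_1\int\lambda_n(|u|^2)u\cdot\na\rho\,dx+R_n
\le8\nu r_1\int\rho\lambda_n(|u|^2)|\cD u|dx+R_n .
\end{aligned}
\]
Here we used $\div(\lambda_nu)=\lambda_n\div u+2\lambda_n'\,u\cdot(\cD u)u$. By \eqref{enn}, the time integral of the right side is at most $C(\nu)\sqrt{r_1}E_0+o(1)$.

To conclude, note that $v=(w-u)/(2\nu)$, $g=v-e$ and $\cA v=\cA e$. Moreover,
\[
\int\rho|g|^4dx=-\int\rho\div(|g|^2g)dx\le4\int\rho|g|^2|\na g|dx,
\]
so $\int\rho|g|^4dx\le16\int\rho|\na g|^2dx$. This gives \eqref{bdn}.\epf

The remaining estimates of this section are local, and uniform in $n$ and $K$. All cylinders have radius at most $1/2$ and lie in $\{t>0\}$. Put
\[
M=\rho\big(|\na Y|^2+|g|^4\big),\qquad\omega(\rho)=P'(\rho)+r_0/\rho .
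\]
Given $X_0=(x_0,t_0)$ and $s,c>0$, the \emph{rescaled solution} is $(c^{-1}\rho,\,sV)(x_0+sx,t_0+s^2t)$. It solves \eqref{app} with $K$ replaced by $sK$ and with a force satisfying
\begin{equation}\label{force}
|F|\le s^2\omega(c\rho)|V|+r_1|V|^3 .
\end{equation}
We begin with the regularity of bounded solutions.

\begin{lemma}\label{l3}
If $|Y|\le4/s$ in $Q_s^-(X_0)$, then the oscillation of $\log\rho$ in $Q_{s/2}^-(X_0)$ is at most a constant $C_1(\nu)$. If also $s^2\omega(\rho)\le1$ in $Q^-_{s/2}(X_0)$, then the rescaled solution satisfies $\|(Y,\na V)\|_{C^{1/2}(Q^-_{1/4})}\le C$.
\end{lemma}
\pf After rescaling, $|\na\log\rho|\le4$. Since $(\log\rho)_t=-\div b-b\cdot g$, a smooth spatial average of $\log\rho$ over $B_1$ has bounded time derivative. This proves the first claim.

For the second, $|V_t-\cL V|\le C(1+|\na V|)$ in $Q_{1/2}^-$. Interior $W^{2,1}_q$ estimates with large $q$ bound $V$ and $\na V$ in $C^{1/2}(Q^-_{1/3})$. The right side of $g_t-\nu\Delta g=-\na(\div\Theta_K(z)+b\cdot g)$ is then the gradient of a bounded function. So $g$ is bounded in $C^{1/2}(Q^-_{1/4})$.\epf

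We now define the excess and the weighted dissipation by
\begin{equation}\label{exc}
\Phi(X,s,c)=\Big(\fint_{Q_s(X)}\xi^{6/5}\Big)^{5/6},\qquad
\xi=\min\Big\{1,\ \Big|\frac\rho c-1\Big|+s|V|+1_{\{s|g|>1\}}\Big\},
\end{equation}
\[
D(X,s)=\iint_{Q_s(X)}|Y|\,1_{\{s|Y|\le3\}}M\,dxdt .
\]
The following decay estimate is the key to the proof. It assumes no pointwise bound on $\rho$, $1/\rho$ or $Y$.

\begin{lemma}\label{l4}
There are $\theta\in(0,1/4)$ and $\ve_1>0$, depending only on $\nu,\ka,r_1$, with the following property. Write $\Phi=\Phi(X,s,c)$, $D=D(X,s)$ and $\bar\omega=s^2\max_{[c/2,2c]}\omega$. If $\Phi+D/c+\bar\omega\le\ve_1$, then there is $c'>0$ such that
\begin{equation}\label{decay}
|c'/c-1|\le C(\Phi+D/c),\qquad\Phi(X,\theta s,c')\le\tfrac12\Phi+CD/c .
\end{equation}
\end{lemma}
\pf We rescale so that $X=0$ and $s=c=1$.

\emph{Step 1: truncation.} Let $\zeta=\chi(\rho)\psi(Y)$, where $\chi$ and $\psi$ are smooth with values in $[0,1]$. We take $\chi=1$ for $|\rho-1|\le1/4$ with support in $\{|\rho-1|<1/2\}$, and $\psi=1$ for $|Y|\le2$ with support in $\{|Y|<3\}$. Set
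\[
Z=(Z_1,Z_2,Z_3)=\big(\zeta\rho V,\ \zeta(\rho-1),\ 1-\zeta\big),\qquad
\cE=\xi^{6/5}+\bar\omega\xi+|Y|1_{\{|Y|\le3\}}M .
\]
Let $\mathcal T$ be the set where $|\rho-1|<1/2$ and $|Y|<3$, but $|\rho-1|>1/4$ or $|Y|>2$. All derivatives of $\zeta$ with respect to $(\rho,Y)$ vanish off $\mathcal T$. Those involving $Y$ also vanish where $|Y|\le2$. We have $\xi\ge1/4$ on $\mathcal T$ and wherever $\zeta\ne1$. Therefore $|Z|\le C\xi$ and
\begin{equation}\label{e1}
1_{\mathcal T}\big(1+|Y||\na Y|+1_{\{|Y|>2\}}|\na Y|^2\big)\le C\cE .
\end{equation}
Next, $|\na\zeta|\le C1_{\mathcal T}(|Y|+1_{\{|Y|>2\}}|\na Y|)$. For $|Y|\le3$ we have $|V||g|\le|V|^{6/5}+|g|^6\le C(\xi^{6/5}+|Y||g|^4)$. With \eqref{force}, these give
\begin{equation}\label{e2}
(1+|\na Y|)|\na\zeta|+\zeta\big(|V||Y|+|F|\big)\le C\cE .
\end{equation}

Call an expression \emph{negligible} if it has the form $F_0+\div F_1$ with $|F_0|+|F_1|\le C\cE$. By \eqref{short}, $Y_t=\div J+O(|Y||\na Y|+|F|)$. For $H$ equal to $1$, to $\rho-1$, or to a component of $\rho V$, we get
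\[
H\zeta_t=\div\big(H\zeta_YJ-H\zeta_\rho\,\rho b\big)+\rho b\cdot\na(H\zeta_\rho)-J:\na(H\zeta_Y)+H\zeta_Y\,O\big(|Y||\na Y|+|F|\big).
\]
Since $|b|\le C|Y|$, this is negligible by \eqref{e1}. A direct computation gives
\[
\begin{aligned}
\partial_tZ_1-\cL Z_1&=\rho V\zeta_t-\rho(\mathbb A\na V-V\otimes b)\na\zeta-\zeta\rho(F,0)
-\div\big(\zeta\rho V\otimes b+\mathbb A(V\otimes\na(\zeta\rho))\big),\\
\partial_tZ_2-\nu\Delta Z_2&=-\div\big(\zeta\rho\Theta_K(z)\big)+(\rho-1)\zeta_t+\rho b\cdot\na\zeta-\nu\div\big((\rho-1)\na\zeta\big),\\
\partial_tZ_3-\nu\Delta Z_3&=-\zeta_t+\nu\div\na\zeta .
\end{aligned}
\]
By \eqref{e2}, every term on the right is negligible, except for $\div(\zeta\rho\Theta_K(z))$.

\emph{Step 2: linear approximation.} Put
\[
\delta=\iint_{Q_1}\cE\,dxdt\le C\big(\Phi^{6/5}+\bar\omega\Phi+D\big),\qquad\eta=\Phi+\delta .
\]
We claim that $Z=Z'+Z''$ in $Q_{1/4}$, where
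\begin{equation}\label{split}
\|Z'\|_{C^{1/2}(Q_{1/4})}\le C\eta,\qquad\|Z''\|_{L^{6/5}(Q_{1/4})}\le C\delta .
\end{equation}
The fundamental solutions of $\partial_t-\cL$ and $\partial_t-\nu\Delta$ are $O(\|X\|^{-3})$, and their gradients are $O(\|X\|^{-4})$. Both bounds are locally in $L^{6/5}$, since $24/5<5$. So, if $F_0$ and $F_1$ are extended by zero outside $Q_1$, the potential of a negligible term has $L^{6/5}(Q_1)$ norm at most $C\delta$.

Let $Z_1''$ and $Z_3''$ be these potentials. The remainders $Z_1'$ and $Z_3'$ solve the homogeneous equations in $Q_1$ and have $L^{6/5}$ norm at most $C\eta$. Hence they are bounded by $C\eta$ in $C^1(Q_{1/2})$.

For $Z_2$, note that $|\zeta\rho\Theta_K(z)|\le C|Z_1|\le C|Z_1'|+C|Z_1''|$. In $Q_{1/2}$ this flux is therefore the sum of a field bounded by $C\eta$ and a field with $L^1$ norm at most $C\delta$. The second field and the negligible terms define $Z_2''$ as before. The interior H\"older estimate for the heat equation with a bounded flux controls $Z_2'$. This proves \eqref{split}.

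\emph{Step 3: decay.} For small $\ve_1$ we have $|Z'|\le1/10$. Put $c'=1+Z_2'(0)$, and let $\xi'$ be the function in \eqref{exc} for the parameters $(\theta,c')$. We claim that
\begin{equation}\label{ptw}
\xi'\le C\big(\theta^{1/2}\eta+\eta^2+|Z''|\big)\qquad\text{in }Q_\theta .
\end{equation}
This is clear where $|Z''|\ge1/10$. Elsewhere $|Z|\le1/5$, so $\zeta\ge4/5$. It follows that $\rho>1/2$, $\theta|g|<1$ and $\theta|V|\le C\theta|Z_1|$. Moreover $\rho-1=Z_2+Z_2Z_3/\zeta$, whence
\[
|\rho-c'|\le|Z_2'-Z_2'(0)|+|Z''|+C|Z|^2 .
\]
This proves \eqref{ptw}. Consequently,
\[
\Phi(0,\theta,c')\le C\theta^{1/2}\eta+C\eta^2+C\theta^{-25/6}\delta .
\]
We choose $\theta$ with $C\theta^{1/2}\le1/4$, and then $\ve_1$ small, to obtain \eqref{decay}.\epf

We can now prove the $\ve$-regularity criterion.

\begin{lemma}\label{l5}
There are $\ve_0>0$ and $\Lambda\ge4$, depending only on $\nu,\ka,r_1$, with the following property. If $c>0$ and
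\begin{equation}\label{eps}
\fint_{Q_r(X_0)}\min\Big\{1,\Big|\frac\rho c-1\Big|+r|Y|\Big\}+\frac1{cr}\iint_{Q_r(X_0)}M\,dxdt+r^2\max_{[c/\Lambda,\Lambda c]}\omega\le\ve_0,
\end{equation}
then $c/\Lambda\le\rho\le\Lambda c$ and $|Y|\le128/r$ in $Q_{r/32}(X_0)$.
\end{lemma}
\pf Take $\Lambda=4e^{C_1}$, with $C_1$ from Lemma \ref{l3}. Rescale so that $X_0=0$ and $r=c=1$.

\emph{Step 1: a good boundary.} Let $s_k=\theta^k/2$ for $k\ge0$, and
\[
D_k(R)=\iint_{Q_1\cap\{|\|X\|-R|<s_k\}}|Y|1_{\{s_k|Y|\le3\}}M\,dxdt .
\]
For every $a\ge0$ we have $\sum_ks_ka\,1_{\{s_ka\le3\}}\le6$. By Fubini's theorem,
\[
\int_{1/16}^{1/8}\sum_kD_k(R)\,dR\le12\iint_{Q_1}M\,dxdt\le12\ve_0 .
\]
Fix $R\in(1/16,1/8)$ with $\sum_kD_k(R)\le C\ve_0$.

Let $X_*\in\partial Q_R=\{\|X\|=R\}$. Then $D(X_*,s_k)\le D_k(R)$, and $\Phi(X_*,s_0,1)\le C\ve_0^{5/6}$ by \eqref{eps}. Starting from $c_0=1$, apply Lemma \ref{l4} repeatedly to define $c_k$, and write $\Phi_k=\Phi(X_*,s_k,c_k)$. As long as the lemma applies and $c_0,\dots,c_{k-1}\in[1/2,2]$, summing \eqref{decay} gives $\sum_{j\le k}\Phi_j+|\log c_k|\le C\ve_0^{5/6}$. So for small $\ve_0$ the iteration never stops, and
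\begin{equation}\label{bdry}
\Phi(X_*,s_k,c_k)\le C\ve_0^{5/6},\qquad\tfrac12\le c_k\le2\qquad\text{for all }k\ge0 .
\end{equation}

\emph{Step 2: the interior.} Let $d(X)$ be the parabolic distance from $X\in\overline{Q_R}$ to $\partial Q_R$. We prove the following claim. If $X\in Q_R$, $d=d(X)$ and $|Y|\le8/d$ in $Q_{d/2}^-(X)$, then
\begin{equation}\label{claim}
\Lambda^{-1}\le\rho(X)\le\Lambda,\qquad|Y(X)|<4/d .
\end{equation}
Choose a nearest point $X_*\in\partial Q_R$, and $k$ with $2d\le s_k<2d/\theta$. Let $\xi$ correspond to $(s_k,c_k)$. Since $Q_d(X)\subset Q_{s_k}(X_*)$, \eqref{bdry} gives
\begin{equation}\label{small}
\big|Q_d(X)\cap\{\xi\ge1/2\}\big|\le C\ve_0d^5 .
\end{equation}
For small $\ve_0$, there is thus a point of $Q^-_{d/4}(X)$ with $1/4\le\rho\le4$. By Lemma \ref{l3} with $s=d/2$, we have $\Lambda^{-1}\le\rho\le\Lambda$ in all of $Q_{d/4}^-(X)$. The second part of that lemma now applies. If $|Y(X)|\ge4/d$, it gives $|Y|>2/d$ in $Q^-_{d/C}(X)$, and so $\xi=1$ there. This contradicts \eqref{small} for small $\ve_0$, and \eqref{claim} follows.

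The function $d|Y|$ is continuous on $\overline{Q_R}$ and vanishes on $\partial Q_R$. If the compact set $\{d|Y|\ge4\}$ were not empty, a point of it with least time coordinate would satisfy the hypothesis of the claim and violate \eqref{claim}. Hence $d|Y|<4$ in $Q_R$, and the claim applies at every point. Since $d\ge1/32$ in $Q_{1/32}$, the lemma is proved.\epf

\section{Compactness results}

We now denote the solutions of Lemma \ref{l1} by $(\rho_n,V_n)$ and let $n\to\infty$. Constants may depend on all the parameters and on the data. Put $P_n(\rho)=\int_0^\rho p_n(s)ds$ and $q_n(\rho)=\rho p_n(\rho)$. We start with the density.

\begin{lemma}\label{l6}
Along a subsequence, for every $T>0$,
\[
\begin{gathered}
\rho_n\to\rho\ \text{ in }C([0,T];L^1),\qquad
\sqrt{\rho_n}\to\sqrt\rho\ \text{ in }L^2(0,T;H^1)\text{ and weakly in }L^2(0,T;H^2),\\
P_n(\rho_n)\to\rho^\ga,\qquad q_n(\rho_n)\to\ga\rho^\ga\quad\text{in }L^1(\Omega\times(0,T)).
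\end{gathered}
\]
If $r_0>0$, then $\rho>0$ almost everywhere.
\end{lemma}
\pf Since $\na^2\sqrt\rho=\sqrt\rho(\frac12\na g+\frac14g\otimes g)$, mass conservation and \eqref{bdn} bound $\sqrt{\rho_n}$ in $L^\infty(0,T;H^1)\cap L^2(0,T;H^2)$. Hence $\na\rho_n$ and $\rho_nb_n$ are bounded in $L^\infty(0,T;L^{3/2})$. The Aubin-Lions lemma and interpolation give the first line. We may assume that $\rho_n\to\rho$ almost everywhere.

Next, $P_n\le q_n$ and $0\le\rho q_n'\le\ga q_n$. For $\rho\ge2$ we also have $\Pi_n(\rho)\ge\rho\,p_n(\rho/2)/8\ge2^{-\ga-2}q_n(\rho)$. Therefore
\begin{equation}\label{qn}
q_n(\rho_n)\le C\big(1+\Pi_n(\rho_n)\big),\qquad
\big|\na\sqrt{q_n(\rho_n)}\big|^2\le\tfrac{\ga^2}4\rho_np_n(\rho_n)|g_n|^2 .
\end{equation}
By Lemma \ref{l2} and Sobolev's inequality, $q_n(\rho_n)$ is bounded in $L^{5/3}(\Omega\times(0,T))$. This gives the second line. The last assertion follows from the bound on $h_n(\rho_n)$ and Fatou's lemma.\epf

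After a further extraction, $M_n1_{\{t<n\}}$ converges locally weakly-$*$ to a finite measure $\mathfrak m$ on $\Omega\times[0,\infty)$. Likewise, let $\mathfrak n$ be the limit of
\[
M_n+\rho_n\lambda_n(|u_n|^2)|u_n|^2\quad\text{if }r_1>0,\qquad M_n+\rho_n|Y_n|^2\quad\text{if }r_1=0 .
\]
We define $\cR$ as the set of points of $\Omega\times(0,\infty)$ having a neighborhood in which $\rho_n+\rho_n^{-1}+|Y_n|$ is bounded uniformly in $n$. This set is open. By Lemma \ref{l5}, $X\in\cR$ as soon as, for some $r$ and $c$,
\begin{equation}\label{crit}
\Psi(X,r,c)\triangleq\limsup_{n\to\infty}\fint_{Q_r(X)}\min\Big\{1,\Big|\frac{\rho_n}c-1\Big|+r|Y_n|\Big\}
+\frac{\mathfrak m(\overline{Q_r(X)})}{cr}+r^2\max_{[c/\Lambda,\Lambda c]}\omega<\ve_0 .
\end{equation}
The next two lemmas show that $\cR$ is large.

\begin{lemma}\label{l7}
For almost every $t_0>0$, $\rho(\cdot,t_0)$ is continuous, and $(x_0,t_0)\in\cR$ if and only if $\rho(x_0,t_0)>0$. Moreover, $\Omega\times(T_*,\infty)\subset\cR$ for some $T_*<\infty$.
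\end{lemma}
\pf Let $I_r=[t_0-r^2,t_0+r^2]$ and $\overline M_n(t)=\int M_n(x,t)dx$. If $t\le n$ and $\overline M_n(t)\le L$, then $\|\na\rho_n^{1/4}(t)\|_{L^4}^4\le L$. By Morrey's inequality, $\rho_n(t)$ then lies in a compact set $\mathcal K_L\subset C(\Omega)$. If in addition $\rho_n(t)\ge c/4$ in $B$, where $B$ is a ball or $\Omega$, then \eqref{bdn} bounds $Y_n(t)$ in $H^1(B)\subset L^6(B)$. Hence
\begin{equation}\label{sob}
\fint_{B_r}r|Y_n(t)|\,dx\le C(L,c,B)\,r^{1/2}\qquad\text{for }B_r\subset B .
\end{equation}

For almost every $t_0$ there is $A$ with $\mathfrak m(\Omega\times I_r)<Ar^2$ for all small $r$. Let $\eta\in(0,1)$. For small $r$ and $n\ge n(r)$, we have $\overline M_n\le A/\eta$ on $I_r$ outside a set of measure $\eta r^2$. Call the remaining times good. As $n\to\infty$ and then $r\to0$,
\[
\sup_{t\in I_r}\|\rho_n(t)-\rho(t_0)\|_{L^1}\to0 .
\]
The $L^1$ and uniform topologies agree on $\mathcal K_{A/\eta}$. Thus $\rho(t_0)$ is continuous, and at good times the convergence is uniform in $x$. If $c=\rho(x_0,t_0)>0$, we can apply \eqref{sob} in a fixed ball around $x_0$. This gives $\limsup_{r\to0}\Psi((x_0,t_0),r,c)\le\eta$, so $(x_0,t_0)\in\cR$. The converse is clear from the definition of $\cR$.

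For the last assertion let $c=\int\rho_0dx$, and let $\eta,r$ be small. Since $\mathfrak m$ is finite, $\mathfrak m(\Omega\times I_r)<\eta^2r^2$ for all $t_0>T_*(\eta,r)$. For large $n$, we then have $\overline M_n\le\eta$ on $I_r$ outside a set of measure $\eta r^2$. At such times $|\rho_n/c-1|\le C\eta^{1/4}$ in $\Omega$, and \eqref{sob} holds with $B=\Omega$ and $L=1$. Hence $\Psi((x_0,t_0),r,c)\le C(\eta^{1/4}+r^{1/2})$ for all $x_0$. It remains to fix $\eta$ and $r$ so that this is less than $\ve_0$.\epf

\begin{lemma}\label{l8}
Let $k=1$ if $r_1>0$ and $k=3$ if $r_1=0$. Then $\mathcal S$ has $\sigma$-finite $\mathcal P^k$ measure.
\end{lemma}
\pf By Vitali's covering lemma, the set where $\limsup_{r\to0}r^{-k}\mathfrak n(\overline{Q_r(X)})>0$ has $\sigma$-finite $\mathcal P^k$ measure. Let $X$ lie outside this set. Write $Q_r=Q_r(X)$ and $c(r)=\fint_{Q_r}\rho$, and assume $\limsup_{r\to0}c(r)>0$. We have to show that $X\in\cR$.

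Clearly $\mathfrak m(\overline{Q_r})=o(r)$. We also have
\begin{equation}\label{kin}
\limsup_{n\to\infty}r^2\fint_{Q_r}\rho_n|Y_n|^2=o(1)\big(1+c(r)\big)\qquad\text{as }r\to0 .
\end{equation}
This is immediate if $r_1=0$. If $r_1>0$, it follows from \eqref{defect} and the inequalities
\[
r^2|u|^2\le\eta+\eta^{-1}r^4\lambda_n(|u|^2)|u|^2,\qquad r^2|g|^2\le\eta+\eta^{-1}r^4|g|^4,
\]
valid for all $\eta>0$ and $n\ge\eta/r^2$.

Since $\na\rho_n=\rho_ng_n$ and $\partial_t\rho_n=-\div(\rho_nb_n)$, the parabolic Poincar\'e inequality and \eqref{kin} give
\begin{equation}\label{osc}
\fint_{Q_r}|\rho-c(r)|\le C\limsup_{n\to\infty}r\fint_{Q_r}\rho_n|Y_n|=o(1)\big(1+c(r)\big).
\end{equation}
In particular $1+c(r/2)\le(1+o(1))(1+c(r))$. So $c(r)=O(r^{-\eta})$ for every $\eta>0$.

Now let $r\to0$ along a sequence on which $c=c(r)$ is bounded below. The last two terms of $\Psi(X,r,c)$ tend to zero. So does the first, by \eqref{osc} and the inequality $\min\{1,r|Y_n|\}\le r\rho_n|Y_n|/c+|\rho_n/c-1|$. Hence $X\in\cR$.\epf

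It remains to identify the limit in $\cR$.

\begin{lemma}\label{l9}
Along a further subsequence, $(\rho_n,Y_n,\na V_n)$ converges locally uniformly in $\cR$. The limit satisfies $\rho>0$, $v=g=\na\log\rho$ and $(\rho,u)\in C^\infty(\cR)$.
\end{lemma}
\pf The convergence follows from Lemma \ref{l3}, applied with small $s$, from \eqref{app}$_1$, and from the Arzel\`a-Ascoli theorem. By \eqref{defect}, $v=g$. On a compact subset of $\cR$ all truncations are inactive for large $n$. So in the limit, $V_t-\cL V$ and $\rho_t-\nu\Delta\rho$ are smooth functions of $(\rho,V,\na V)$, which is H\"older continuous. Iterating the Schauder estimates gives smoothness.\epf

\section{Proof of Theorem \ref{th1}}

Lemmas \ref{l6}--\ref{l9} give the smoothness in $\cR$ and (i)--(iii). In particular $\rho=0$ almost everywhere outside $\cR$. We extend $u$, $g$ and their gradients by zero there, and work on $\Omega\times(0,T)$.

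We use the following consequence of Vitali's theorem. Let $1<q<\infty$. Suppose that $\sigma_n\to\sigma$ in $L^q$, that $\sigma=0$ almost everywhere outside $\cR$, and that $H_n$ is bounded in $L^{q'}$ and converges pointwise in $\cR$ to $H$. Then $\sigma_nH_n\to\sigma H1_{\cR}$ in $L^1$. We apply this with $\sigma_n=\sqrt{\rho_n}$, $\sqrt{q_n(\rho_n)}$ and $\rho_n^{1/4}$. By Lemma \ref{l2}, we obtain in $L^1$
\begin{equation}\label{conv}
\rho_n(Y_n,b_n,\na V_n)\to\rho(Y,u,\na V),\qquad
\rho_nF_n\to\ga\rho^\ga g+r_0u+r_1\rho|u|^2u .
\end{equation}
For the term with $r_0>0$, we used instead that $\rho_na_nu_n$ is bounded in $L^2$ and that $\cR$ has full measure.

In the same way $\na P_n(\rho_n)=q_n(\rho_n)g_n\to\ga\rho^\ga g$, so $\ga\rho^\ga g=\na P$. By \eqref{K}, \eqref{defect} and Lemma \ref{l6}, the limit $\rho\na g$ of $\rho_n\na v_n$ equals $\mathbb K$. The continuity equation and $\rho(0)=\rho_0$ follow at once. Since $\na\sqrt\rho=0$ almost everywhere on $\{\rho=0\}$, we may also take $\sigma_n=\na\sqrt{\rho_n}$ in
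\[
\na(\rho_nu_n)=\rho_n\na u_n+2\sqrt{\rho_n}u_n\otimes\na\sqrt{\rho_n}.
\]
This gives \eqref{G} with $\mathbb G=\sqrt\rho\na u$.

The convective term could concentrate on the vacuum, so we renormalize as in \cite{LV}. Let $\beta\in C_c^\infty(\mathbb R^3;\mathbb R^3)$ be the identity near $0$, and put $\beta_L(u)=L\beta(u/L)$. By \eqref{app},
\[
\begin{aligned}
&\partial_t\big(\rho_n\beta_L(u_n)\big)+\div\big(\rho_n\beta_L(u_n)\otimes b_n\big)\\
&\qquad=\div\big(\rho_n\beta_L'(u_n)(2\nu\cD u_n+\ka^2\nt v_n)\big)-\rho_n\beta_L'(u_n)F_n+O(M_n/L).
\end{aligned}
\]
Test this with $\phi$. Since $|\beta_L(u)-u|\le C|u|^2/L$, the initial term is $\int m_0\cdot\phi(x,0)dx+O(1/L)+o(1)$. The factors $\beta_L(u_n)$ and $\beta_L'(u_n)$ are bounded and converge in $\cR$, and the limits in \eqref{conv} vanish outside $\cR$. So we can let $n\to\infty$, with an error $O(1/L)$. Then we let $L\to\infty$ by dominated convergence, and obtain \eqref{mom}.

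The estimates \eqref{en} and \eqref{bd} follow from Lemma \ref{l2}, \eqref{qn}, Fatou's lemma and weak lower semicontinuity. For the last term of \eqref{bd}, we use
\[
8\ka\sqrt{r_1}\,|u\otimes\na\sqrt\rho|^2\le r_1\rho|u|^4+\ka^2\rho|g|^4 .
\]
Let $r_1>0$. For $n\ge L^2$,
\[
\big|\na\big(\sqrt{\rho_n}\beta_L(u_n)\big)\big|^2\le C\rho_n\big(|\na u_n|^2+\lambda_n(|u_n|^2)|u_n|^2+|g_n|^4\big).
\]
Letting $n\to\infty$ and then $L\to\infty$ gives $\sqrt\rho u\in L^2(0,T;H^1)$. Its gradient is the classical one in $\cR$ and vanishes almost everywhere on $\{\sqrt\rho u=0\}$. This completes (iv).

Finally, let the data be smooth with $\rho_0>0$. On a compact subinterval of its lifespan, the classical solution, with $v=\na\log\rho$, solves \eqref{app} for all large $n$. By uniqueness it coincides there with $(\rho_n,u_n)$, and hence with $(\rho,u)$. Theorem \ref{th1} is proved.\epf

\section{Proof of Theorem \ref{th2}}

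We look for a solution that depends only on $x=x_1$ and $t$, with velocity $(u,0,0)$. Let $\beta=\sqrt{\ka^2-\nu^2}$. Replacing $(t,u)$ by $(\beta t,u/\beta)$ changes $(\nu,\ka,r_1,P)$ into $(\nu/\beta,\ka/\beta,\beta r_1,P/\beta^2)$. We may therefore assume that
\[
\ka^2=1+\nu^2,\qquad\delta\triangleq\nu+r_1\le3\delta_0,\qquad P=a\rho^\ga\quad(a>0).
\]
With $g=(\log\rho)_x$, the equations give
\begin{equation}\label{1d}
\begin{aligned}
(\log\rho)_t&=-(u_x+ug),\qquad g_t=-(u_x+ug)_x,\\
u_t+uu_x&=2\nu(u_{xx}+gu_x)+\ka^2(g_{xx}+gg_x)-P'(\rho)g-r_1u^3 .
\end{aligned}
\end{equation}
Put $\mu=\nu+i$, and introduce the complex effective velocity $W=u+\mu g$. Thus
\begin{equation}\label{ug}
g=\operatorname{Im}W,\qquad u=\operatorname{Re}W-\nu\operatorname{Im}W .
\end{equation}
Since $\mu+\bar\mu=2\nu$ and $\mu\bar\mu=\ka^2$, the equations for $g$ and $u$ are equivalent to
\begin{equation}\label{W}
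\mathcal N(W)\triangleq W_t-\bar\mu W_{xx}+WW_x+N(W)=-P'(\rho)g,\qquad N(W)\triangleq-2\nu gW_x+r_1u^3 .
\end{equation}
We place the singularity at $t=0$ and write $\tau=-t>0$ and $\langle y\rangle=1+|y|$. The function $W_*=\tau^{-1/2}U(x/\sqrt\tau)$ satisfies $\mathcal N(W_*)=0$ if and only if
\begin{equation}\label{prof}
\big(\bar\mu U'-\tfrac12yU-\tfrac12U^2\big)'=N(U).
\end{equation}

\begin{lemma}\label{l10}
If $\delta_0$ is small, then \eqref{prof} has a smooth odd solution on $\mathbb R$ with $\langle y\rangle|U|+\langle y\rangle^2|U'|\le C$ and $U'(0)=2+O(\delta)$.
\end{lemma}
\pf All constants in this proof are absolute. Let $\psi=y^2-2\bar\mu$ and $U_0=-4\bar\mu y/\psi$. Then
\[
\bar\mu U_0'-\tfrac12yU_0-\tfrac12U_0^2=2\bar\mu,\qquad U_0'(0)=2 .
\]
So $U=U_0+\varphi$ solves \eqref{prof} if, for some constant $k\in\mathbb C$,
\begin{equation}\label{phi}
\bar\mu\varphi'-\Big(\frac y2+U_0\Big)\varphi=k+f_\varphi,\qquad f_\varphi\triangleq\frac12\varphi^2-\int_y^\infty N(U_0+\varphi)\,ds .
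\end{equation}

To get estimates which are uniform as $\nu\to0$, we work in the sector $\Sigma=\{|\arg y|\le\pi/8\}$. There $|\psi|$ is comparable to $\langle y\rangle^2$. We consider functions in $C^1(\Sigma)$ that are holomorphic in the interior, with the two norms
\[
\|\varphi\|_1=\sup_\Sigma\big(\langle y\rangle|\varphi|+\langle y\rangle^2|\varphi'|\big),\qquad
\|f\|_0=\sup_\Sigma\big(|f|+\langle y\rangle|f'|\big).
\]
The formulas \eqref{ug} are extended holomorphically, with $\overline{U(\bar y)}$ in place of $\overline{U(y)}$. The integral in \eqref{phi} is taken along a horizontal ray. For $\|\varphi\|_1\le1$ we have $|N(U_0+\varphi)|\le C\delta\langle y\rangle^{-3}$. Hence, in the unit ball,
\begin{equation}\label{fphi}
\|f_\varphi\|_0\le C\big(\delta+\|\varphi\|_1^2\big),\qquad
\|f_\varphi-f_{\tilde\varphi}\|_0\le C\big(\delta+\|\varphi\|_1+\|\tilde\varphi\|_1\big)\|\varphi-\tilde\varphi\|_1 .
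\end{equation}

An integrating factor for \eqref{phi} is $I=\psi^2e^{-y^2/(4\bar\mu)}$. Let $\vartheta=e^{-i\pi/4}$. The path $s=(y^2+\vartheta l)^{1/2}$, $l\ge0$, stays in $\Sigma$. Integrating along it, define
\[
Gf(y)=-\frac1{\bar\mu I(y)}\int_y^\infty I(s)f(s)\,ds
=-\frac{\vartheta}{2\bar\mu}\int_0^\infty\Big(1+\frac{\vartheta l}{\psi(y)}\Big)^2e^{-\vartheta l/(4\bar\mu)}\,\frac{f(s)}s\,dl .
\]
We have $\operatorname{Re}(\vartheta/\bar\mu)\ge1/2$ and $|s|^4\ge|y|^4+l^2$. So the integral converges and $|Gf|\le C\langle y\rangle^{-1}\|f\|_0$. By Cauchy's theorem,
\[
\bar\mu(Gf)'-(y/2+U_0)Gf=f .
\]
This equation bounds $(Gf)'$ for $|y|\le1$. For $|y|\ge1$ we differentiate the second integral, using $|\partial s/\partial y|=|y/s|\le1$. Altogether $\|Gf\|_1\le C\|f\|_0$. A Gaussian integration gives $G1(0)=-2\sqrt{\pi/\bar\mu}$, which is bounded away from zero.

By \eqref{fphi}, the map
\[
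\varphi\mapsto Gf_\varphi-\frac{Gf_\varphi(0)}{G1(0)}\,G1
\]
is a contraction of a ball $\|\varphi\|_1\le C\delta$ when $\delta_0$ is small. Its fixed point solves \eqref{phi} and vanishes at $0$. On $[0,\infty)$, $U$ is therefore a smooth solution of the regular second order equation \eqref{prof}, with $U(0)=0$. This equation is invariant under $U(y)\mapsto-U(-y)$. So the odd extension of $U$ is a smooth solution.\epf

From now on constants may depend on $\nu,r_1,a,\ga$, but not on the time $T\le1$ chosen below. Let $(\hat u,\hat g)$ and $(u_*,g_*)$ correspond to $U$ and $W_*$ through \eqref{ug}. The imaginary part of \eqref{prof} says that
\[
\hat u'+(y/2+\hat u)\hat g\equiv\hat u'(0)\triangleq\alpha=2+O(\delta).
\]
So $\alpha\in(1,3)$ for small $\delta_0$, and $\hat g=2\alpha/y+O(|y|^{-3})$ at infinity. It follows that $\ell_*\triangleq\alpha\log\tau+\int_0^{x/\sqrt\tau}\hat g\,dy$ satisfies
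\begin{equation}\label{ell}
\partial_x\ell_*=g_*,\qquad\partial_t\ell_*=-(\partial_xu_*+u_*g_*),\qquad\ell_*=\alpha\log(x^2+\tau)+O(1).
\end{equation}

The linearization of $\mathcal N$ at $W_*$ is
\[
L\phi=\phi_t-\bar\mu\phi_{xx}+A_1\phi_x+A_0\phi,\qquad|A_j|\le C(|x|+\sqrt\tau)^{j-2},
\]
where the $A_j(x,t)$ are real-linear maps of $\mathbb C$. The operator $L$ preserves oddness and is invariant under parabolic scaling. We construct a right inverse of $L$, leaving the initial value free.

\begin{lemma}\label{l11}
There is $\sigma\in(0,1/2)$ with the following property. For each $T$ there is a real-linear map $S$ which assigns to every continuous odd $f$ on $\mathbb R\times[-T,0)$ with $\|f\|_*\triangleq\sup\tau^{3/2-\sigma}|f|<\infty$ an odd solution $\phi=Sf$ of $L\phi=f$. The functions $\phi$ and $\phi_x$ are continuous, and
\begin{equation}\label{S}
|\phi|+\sqrt\tau|\phi_x|\le C\tau^{\sigma-1/2}\|f\|_* .
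\end{equation}
\end{lemma}
\pf By scaling we may take $T=1$. Let $\mathcal X$ be the real Banach space of odd functions $\phi:\mathbb R\to\mathbb C$ such that $\phi$ and $\phi'$ are bounded and uniformly continuous. Since $\operatorname{Re}\bar\mu>0$, the Cauchy problem for $L$ is well posed in $\mathcal X$ on $[-1,-1/4]$. For $\phi_k(y)=2^{-k}\phi(2^{-k}y,-4^{-k})$, the equation $L\phi=f$ becomes
\begin{equation}\label{rec}
\phi_{k+1}=\mathcal M\phi_k+f_k,\qquad\|f_k\|_{\mathcal X}\le C4^{-k\sigma}\|f\|_* .
\end{equation}
Here $\mathcal M$ is a fixed bounded operator on $\mathcal X$, and $f_k$ depends linearly on $f$.

Let $\mathcal M_0$ be the corresponding operator for $A_0=A_1=0$. Then
\[
\mathcal M_0^k\phi=2^{-k}\big(e^{(1-4^{-k})\bar\mu\partial_x^2}\phi\big)(2^{-k}\,\cdot\,),
\]
so $\mathcal M_0$ has spectral radius at most $1/2$. Up to a dilation, $(\mathcal M-\mathcal M_0)\phi$ is the Duhamel integral of a function bounded by $C\langle x\rangle^{-1}\|\phi\|_{\mathcal X}$. Hence it and its derivative obey the same bound, and the derivative is uniformly H\"older continuous. So $\mathcal M-\mathcal M_0$ is compact.

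The spectrum of $\mathcal M$ outside the closed disc of radius $1/2$ is therefore discrete. Choose $\sigma\in(0,1/2)$ so that it avoids the circle of radius $4^{-\sigma}$. Let $\mathcal Q_-$ and $\mathcal Q_+$ be the (real) spectral projections for the inside and the outside of this circle. Then
\[
\phi_k=\sum_{0\le j<k}\mathcal M^{k-1-j}\mathcal Q_-f_j-\sum_{j\ge k}\mathcal M^{k-1-j}\mathcal Q_+f_j
\]
solves \eqref{rec}, and $\|\phi_k\|_{\mathcal X}\le C4^{-k\sigma}\|f\|_*$. The solution with initial value $\phi_0$ satisfies \eqref{S}.\epf

\noindent\emph{Proof of Theorem \ref{th2}.} Take an even $\chi\in C_c^\infty(-3/4,3/4)$ with $\sum_{k\in\mathbb Z}\chi(x-k)=1$. Then $\chi=1$ on $[-1/4,1/4]$. For $f$ continuous, odd and $1$-periodic in $x$, with $\|f\|_*\le T^{1/2}$, put $\phi=Sf$ and
\[
W(x,t)=\sum_{k\in\mathbb Z}\big(\chi(W_*+\phi)\big)(x-k,t).
\]
This function is odd and periodic. Define $(u,g)$ by \eqref{ug}, and an even periodic density by
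\begin{equation}\label{rho}
\log\rho(x,t)=\int_{1/2}^xg(x',-T)\,dx'-\int_{-T}^t(u_x+ug)(x,t')\,dt' .
\end{equation}
For $|x|\le1/2$, \eqref{S} gives $|g-g_*|\le C$ at $t=-T$, and
\[
|u_x+ug-\partial_xu_*-u_*g_*|\le C\tau^{\sigma-1},
\]
which is integrable in time. We compare \eqref{rho} with \eqref{ell}, and argue in the same way for the difference of two functions $f,\tilde f$. This yields
\begin{equation}\label{rhob}
\log\rho=\alpha\log(x^2+\tau)+O(1),\qquad|\log\rho-\log\tilde\rho|\le CT^{\sigma-1/2}\|f-\tilde f\|_*\qquad(|x|\le\tfrac12).
\end{equation}

The remainder $R(f)=\mathcal N(W)+P'(\rho)g-f$ is continuous, odd and periodic. We estimate it at $f=0$, and we estimate its pointwise Lipschitz constant with respect to $\|f\|_*$.
\begin{itemize}
\item For $|x|\le1/4$, $\mathcal N(W)-f$ consists of terms of the types $\phi\phi_x$, $W_*\phi^2$ and $\phi^3$. They vanish at $f=0$ and have Lipschitz constant $CT^{1/2}\tau^{2\sigma-3/2}$.
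\item For $1/4\le x\le3/4$, the functions $W_*$, $\partial_xW_*$, $A_0$, $A_1$ are bounded at $x$ and at $x-1$, and $\sum_k(\chi f)(x-k)=f(x)$. So $\mathcal N(W)-f$ consists of terms of the types $1$, $\phi$, $\phi_x$, $\phi^2$, $\phi\phi_x$, $\phi^3$ with bounded coefficients. It is bounded at $f=0$ and has Lipschitz constant $C(\tau^{\sigma-1}+T^{1/2}\tau^{2\sigma-3/2})$.
\item By \eqref{rhob}, $\rho$ is bounded. So $|P'(\rho)g|\le C\tau^{-1/2}$, and this term has Lipschitz constant $C(\tau^{\sigma-1/2}+T^{\sigma-1/2}\tau^{-1/2})$.
\end{itemize}
Multiplying by $\tau^{3/2-\sigma}$, we obtain
\[
\|R(0)\|_*\le CT^{1-\sigma},\qquad\|R(f)-R(\tilde f)\|_*\le CT^{1/2}\|f-\tilde f\|_* .
\]
Since $\sigma<1/2$, the map $f\mapsto-R(f)$ is a contraction of the ball $\|f\|_*\le T^{1/2}$ for small $T$.

At its fixed point, \eqref{W} holds in the sense of distributions. The imaginary part of \eqref{W} is $g_t=-(u_x+ug)_x$, so \eqref{rho} gives $(\log\rho)_x=g$. Hence $(\rho,u)$ satisfies \eqref{1d}, that is, \eqref{qns}. The functions $W$, $W_x$, $\log\rho$ and the first derivatives of $\log\rho$ are locally bounded. Parabolic regularity then shows that the solution is smooth for $-T<t<0$. We restrict it to $[-T/2,0)$, shift time, and rename $T/2$ as $T$. Then \eqref{rhob} is \eqref{cav}, and Theorem \ref{th2} is proved.\epf

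\end{document}
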